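\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\fkh}{\mathfrak{h}}
\newcommand{\fkl}{\mathfrak{l}}
\newcommand{\fkm}{\mathfrak{m}}
\newcommand{\fku}{\mathfrak{u}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\U}{\mathrm{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Igs}{\mathrm{Igs}}
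\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\title[Local heights at primes of bad reduction]{Local heights of diagonal cycles on unitary Shimura varieties at primes of bad reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Gan--Gross--Prasad cycle on the Shimura variety of $\U(n)\times\U(n+1)$ at finite places where the level is deep and the CM extension may be ramified. In every rank and every residue characteristic, we construct test functions with nonzero relative character for which the local heights vanish. At split places this is done for all tempered representations. At non-split places it is done for all uniform pairs of large depth, hence for all but finitely many distinguished twists of any given representation. The proof uses the Hodge--Tate period map in place of a regular model and an arithmetic transfer identity.
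\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
A principal reason for constructing regular integral models of unitary Shimura varieties is the arithmetic Gan--Gross--Prasad conjecture \cite{GGP}. It relates the height of a diagonal cycle to the central derivative of a Rankin--Selberg $L$-function. In the relative trace formula approach \cite{Zha12,RSZ}, both quantities are written as sums of local terms. At places of good reduction, the terms are matched by the arithmetic fundamental lemma \cite{Zha21,MZ}. At a bad place, the usual method is to find a regular model and then to prove an arithmetic transfer identity on it.

This has been carried out for certain maximal parahoric levels at inert places \cite{ZZh,LMZ}. At ramified places, He, Luo and Shi \cite{HLS} constructed semi-stable models at maximal parahoric level. Luo, Rapoport and Zhang \cite{LRZ} used them to formulate arithmetic transfer conjectures, which they proved in the lowest dimensions. Further regular models, again at maximal parahoric level, are constructed in \cite{YaZZ1,YaZZ2}.

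These restrictions on the level pass to the global results. The $p$-adic height formula of Disegni and Zhang \cite{DZ} assumes that the CM extension is everywhere unramified and that the places above $2$ split. It also assumes that the representations have conductor at most one at inert places, and that one of the two is unramified at each split place.

In this paper we treat bad places by another method. By multiplicity one, a height formula needs to be checked for only one pair of test functions with nonzero relative character at each place. For a large class of representations, we find such a pair whose local heights are zero.

\subsection{Diagonal cycles}\label{sec:setup}
Let $F/F_0$ be a CM extension with $F_0\neq\BQ$. Let $V^\flat$ be a hermitian space of dimension $n\geq 2$, of signature $(n-1,1)$ at one real place and positive definite at the others. Put $V=V^\flat\oplus Fe$ with $(e,e)=1$, and consider the diagonal embedding
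\[
H=\U(V^\flat)\hookrightarrow G=\U(V^\flat)\times\U(V).
\]
We use the PEL variants of \cite[\S 3]{RSZ}, with groups
\[
\wt H=Z^\BQ\times\Res_{F_0/\BQ}H,\qquad \wt G=Z^\BQ\times\Res_{F_0/\BQ}G,
\]
where $Z^\BQ\subset\Res_{F/\BQ}\mathbb{G}_m$ is the torus of elements with rational norm to $F_0$. For neat $K\subset\wt G(\BA_f)$, the Shimura variety $X_K$ of $\wt G$ is smooth and projective of dimension $2n-1$ over a number field $E\supset F$.

Write $G_f$ and $H_f$ for the groups of finite adelic points. For $g\in G_f$, let $Y_g$ be the Shimura variety of $\wt H$ of level $\wt H(\BA_f)\cap gKg^{-1}$, mapped to $X_K$ by right translation by $g$. A $K$-invariant function $\phi\in C_c^\infty(H_f\backslash G_f)$ defines a cycle of codimension $n$,
\[
Z(\phi)=\sum_{g\in H_f\backslash G_f/K}\phi(g)\,[Y_g].
\]

Let $\nu$ be a finite place of $E$, and let $\ell$ be a prime not below $\nu$. The \emph{local height} $\langle Z_1,Z_2\rangle_\nu\in\Ql$ of Beilinson is defined for two cycles of codimension $n$ with disjoint supports whose classes in $H^{2n}(X_{K,E_\nu},\Ql(n))$ vanish, see \S\ref{sec:index}. It is the local term at $\nu$ of the Beilinson--Bloch height, and also of the $\ell$-adic height.

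Let $v$ be a finite place of $F_0$. An irreducible representation $\pi_v$ of $G_v=G(F_{0,v})$ is \emph{distinguished} if it carries a nonzero $H_v$-invariant linear form $\lambda$. Such a form is unique up to scalar \cite{AGRS}. For unitary $\pi_v$ and $\phi_1,\phi_2\in C_c^\infty(H_v\backslash G_v)$, the \emph{relative character} is
\[
J_{\pi_v}(\phi_1,\phi_2)=\sum_u\int_{H_v\backslash G_v}\phi_1(x)\lambda(xu)\,dx\cdot\int_{H_v\backslash G_v}\phi_2(x)\ov{\lambda(xu)}\,dx,
\]
where $u$ runs through an orthonormal basis of $\pi_v$. It is the local factor in the conjectural height formula.

\subsection{Vanishing of local heights}
At a non-split place we use the notion of a pair $\pi_v=\pi_v^\flat\boxtimes\pi_v^\sharp$ that is \emph{$c$-uniform of size $\rho$}, see Definition \ref{def:uniform}. Roughly speaking, $\rho$ is the depth, and uniformity says that the leading terms of $\pi_v^\sharp$ and of the dual of $\pi_v^\flat$ have no common eigenvalue. The constants $\rho_0(v,c)$ below depend only on $c$ and on the local hermitian spaces.

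For a finite set $\Sigma$ of places of $F_0$, let $\BT^\Sigma$ be the spherical Hecke algebra of $G$ away from $\Sigma$. Our main result is the following.

\begin{theorem}[cf. \S\ref{sec:proof}]\label{thm:main}
Let $\pi$ be a cuspidal automorphic representation of $G$ whose weak base change $\Pi_n\boxtimes\Pi_{n+1}$ is cuspidal and hermitian, with $L(\frac12,\Pi_n\times\Pi_{n+1})=0$. Let $S$ be a nonempty finite set of finite places of $F_0$. Assume that, for each $v\in S$, the representation $\pi_v$ is tempered and distinguished, and that one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $v$ splits in $F$;
\item $v$ is inert or ramified, and $\pi_v$ is $c$-uniform of size at least $\rho_0(v,c)$ for some $c$.
\end{enumerate}
Then there are functions $\phi_{1,v},\phi_{2,v}\in C_c^\infty(H_v\backslash G_v)$ for $v\in S$, depending only on $\pi_v$, with the following properties.
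\begin{enumerate}[label=(\roman*)]
\item We have $J_{\pi_v}(\phi_{1,v},\phi_{2,v})\neq0$.
\item Let $\phi_1,\phi_2\in C_c^\infty(H_f\backslash G_f)$ have these components at $S$ and be arbitrary elsewhere. Let $\ell$ be a prime not below $S$, and let $\Sigma$ be sufficiently large. There is $T_0\in\BT^\Sigma$, with eigenvalue $1$ on $\pi$ and $\pi^\vee$, such that for all $T_1,T_2\in T_0\BT^\Sigma$ the cycles $T_1Z(\phi_1)$ and $T_2Z(\phi_2)$ have disjoint supports, and
\[
\langle T_1Z(\phi_1),T_2Z(\phi_2)\rangle_\nu=0
\]
at every place $\nu$ above $S$ at which the local height is defined.
\end{enumerate}
\end{theorem}

In the setting of the arithmetic Gan--Gross--Prasad conjecture the root number is $-1$, so the central value does vanish. There is no condition on the residue characteristic of $v$ or on the ramification of $F/F_0$. Condition (b) can be arranged by twisting.

\begin{corollary}\label{cor:twist}
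Let $\pi=\pi^\flat\boxtimes\pi^\sharp$ be a cuspidal automorphic representation of $G$ with cuspidal hermitian base change, and let $S$ be any nonempty finite set of finite places at which it is tempered. For each non-split $v\in S$ there is a finite set of characters of $\U(1)(F_{0,v})$ with the following property. Let $\chi$ be an automorphic character of $\U(1)$ whose components avoid these sets. Suppose that $(\pi^\flat\otimes\chi\circ\det)\boxtimes\pi^\sharp$ is distinguished at $S$ and has vanishing central $L$-value. Then the conclusion of Theorem \ref{thm:main} holds for this twist.
\end{corollary}

\begin{remark}
The local height is defined for all $T_1,T_2\in T_0\BT^\Sigma$, after a further choice of $T_0$, as soon as the Hecke eigensystems of $\pi$ and $\pi^\vee$ do not occur in $H^{2n}(X_{K,E_\nu},\Ql(n))$. This is the usual setting for these heights, compare \cite{LL,DZ}. It plays no other role in our proof.
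\end{remark}

\subsection{The relative trace formula}
For our test functions, the local terms at $S$ of the derivative of the Jacquet--Rallis trace formula vanish as well (Proposition \ref{prop:rtf}). So at every $v\in S$ the geometric and the analytic terms agree, with no correction term. This is the analogue, for Beilinson's local heights, of the semi-global identity conjectured in \cite[Conj.~8.13]{RSZ}. That conjecture is formulated at non-split places only for hyperspecial and certain parahoric levels. In the situation of Corollary \ref{cor:twist}, the set $S$ may be taken to contain all bad places.

\subsection{Comments}
The idea of the proof is as follows. The two cycles lie over disjoint closed subsets of the Hodge--Tate flag variety, so their local height is a linking number. One of them transforms under a small compact subgroup by a character that is nontrivial on the relevant unipotent radicals. This removes the contribution of every non-basic point. The contribution of the basic locus is a sum of periods on a definite unitary group, and these vanish with the central $L$-value.

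Several ingredients are borrowed. The use of regular test functions, and of Hecke operators to remove unwanted terms, goes back to \cite{YZZ,Zha12,LL}. The description of the fibers of the period map is due to \cite{CS}, and we use it in the form given in \cite{MZh,DvHKZ,Kim}. The vectors in \S\ref{sec:split} are those of Howe and Rodier \cite{Rod}. The vectors in \S\ref{sec:nonsplit} are microlocalized in the sense of Nelson and Venkatesh \cite{NV}, and our notion of uniformity is modeled on that of Hu and Nelson \cite{HN}. The minimality argument in \S\ref{sec:nonsplit} is a relative version of one of Moy and Prasad \cite{MP}. To our knowledge, the application of these tools to local heights is new.

Our results fall short of the full conjecture in two ways. First, we do not treat non-split places where $\pi_v$ has small depth or is not uniform. These include the vertex levels of \cite{HLS,LRZ}, so the two methods are complementary. Second, we prove no global height formula. For complex heights one also needs the archimedean comparison, for which see \cite{Qiu} in the case of the two-dimensional ball. For $p$-adic heights one needs the remaining steps of \cite{DZ} without the running hypotheses of that paper.

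\subsection{The structure of the paper}
Section \ref{sec:local} is local and constructs the test functions. Section \ref{sec:HT} describes the cohomology of the Shimura variety over the diagonal of the flag variety. Theorem \ref{thm:main} is proved in Section \ref{sec:heights}, and Section \ref{sec:rtf} treats the analytic side.

\subsection{Notations}
\begin{itemize}[leftmargin=*]
\item We fix an isomorphism $\BC\simeq\Ql$.
\item If $\psi$ is a character of a compact open subgroup $K$ and $\pi$ is a smooth representation, then $\pi^{K,\psi}$ is the subspace on which $K$ acts by $\psi$.
\item $\BP(W)$ is the space of lines in $W$.
\item The absolute value on $\ov\BQ_p$ satisfies $|p|=p^{-1}$.
\end{itemize}

\section{Test functions}\label{sec:local}

\subsection{Basic setup}
In this section we fix a place $v$ of $F_0$ above $p$ and omit it from the notation. Thus $F_0$ is a $p$-adic field, $F$ is a quadratic \'etale $F_0$-algebra, and $G$ and $H$ are $p$-adic groups.

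An element $(g_1,g_2)\in G$ is \emph{regular semi-simple} if, for $\gamma=g_1^{-1}g_2$, the vectors $e,\gamma e,\dots,\gamma^ne$ form an $F$-basis of $V$.

Let $w$ be a place of $F$ above $v$, and put $V_w=V\otimes_FF_w$. By a \emph{$w$-subspace} we mean a nonzero $F_w$-subspace $W\subset V^\flat_w$, which we require to be totally isotropic if $F$ is a field. Let $N_W\subset\U(V)$ be the unipotent radical of the stabilizer of $W$. We view it in the second factor of $G$.

\begin{definition}\label{def:datum}
Let $K\subset G$ be an open pro-$p$ subgroup and let $\psi$ be a smooth character of $K$.

(i) The pair $(K,\psi)$ is \emph{cuspidal at $w$} if $\psi$ is nontrivial on $K\cap N_W$ for every $w$-subspace $W$.

(ii) Let $\pi$ be irreducible with nonzero invariant form $\lambda$, and let $g\in G$. The triple $(K,\psi,g)$ is a \emph{test datum} for $\pi$ if:
\begin{enumerate}[label=(TD\arabic*)]
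\item\label{TD1} every element of $gK$ is regular semi-simple;
\item\label{TD2} the forms $u\mapsto\lambda(u)$ and $u\mapsto\lambda(gu)$ on $\pi^{K,\psi}$ are nonzero and proportional;
\item\label{TD3} for each $w\mid v$, either $(K,\psi)$ or its conjugate $(gKg^{-1},\psi(g^{-1}\cdot g))$ is cuspidal at $w$.
\end{enumerate}
\end{definition}

By \ref{TD2}, the character $\psi$ is trivial on $K\cap H$ and on $K\cap g^{-1}Hg$. Hence a test datum defines functions $\phi_1$ and $\phi_2$ on $H\backslash G$, supported on $HK$ and $HgK$ respectively, by
\begin{equation}\label{eq:phi}
\phi_1(hk)=\psi(k)^{-1},\qquad\phi_2(hgk)=\psi(k).
\end{equation}
If $\pi$ is unitary, then $J_\pi(\phi_1,\phi_2)$ is a positive multiple of $\sum_u\lambda(u)\ov{\lambda(gu)}$, where $u$ runs through an orthonormal basis of $\pi^{K,\psi}$. So \ref{TD2} gives
\begin{equation}\label{eq:J}
J_\pi(\phi_1,\phi_2)\neq0.
\end{equation}

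\subsection{The split case}\label{sec:split}

\begin{theorem}\label{thm:split}
If $v$ is split, then every irreducible tempered representation of $G$ has a test datum.
\end{theorem}

\begin{proof}
Let $w,\ov w$ be the places above $v$. Choose a basis $e_1,\dots,e_n$ of $V_w^\flat$ and put $e_{n+1}=e$. Then $G=\GL_n(F_0)\times\GL_{n+1}(F_0)$, and $V_{\ov w}$ is the dual of $V_w$. Let $O$ be the ring of integers of $F_0$, let $\varpi$ be a uniformizer, and let $\psi_0$ be an additive character of conductor $O$.

For $r\geq1$, put $K_m=1+\varpi^rM_m(O)$, and let $N_m$ be the upper triangular unipotent subgroup of $\GL_m(F_0)$. The formula
\[
\theta(x)=\psi_0\Bigl(\varpi^{-2r}\sum_ix_{i,i+1}\Bigr)
\]
defines a character of $K_m$ and a character of $N_m$. Let $w_m$ be the antidiagonal permutation matrix. We show that, for large $r$, a test datum is given by
\[
K=K_n\times K_{n+1},\qquad\psi=\theta^{-1}\boxtimes\theta,\qquad g=(w_n,w_{n+1}).
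\]
Since $\pi$ is tempered, it is generic. Let $u\mapsto\mathcal W_u$ be its Whittaker model for the character $\theta^{-1}\boxtimes\theta$ of $N=N_n\times N_{n+1}$.

\smallskip\noindent(1) \emph{For large $r$ there is $u\in\pi^{K,\psi}$ with $\mathcal W_u(1)\neq0$.}
Fix a Whittaker function $\mathcal W^0$ for the character with $r=0$, such that $\mathcal W^0(1)\neq0$. Take $r$ so large that $K$ fixes $\mathcal W^0$. Let $d\in G$ have components $\diag(\varpi^{-2r(m-1)},\dots,\varpi^{-2r},1)$ for $m=n,n+1$. Then $x\mapsto\mathcal W^0(dxd^{-1})$ lies in our Whittaker model. It is fixed by the lower triangular part $K^-$ of $K$, because $dK^-d^{-1}\subset K$. We have $K=(K\cap N)K^-$, and $\psi$ is trivial on $K^-$. Hence the projection of this function to $\pi^{K,\psi}$ has the same value at $1$.

\smallskip\noindent(2) \emph{Let $\mathcal W$ be a function on $\GL_{n+1}(F_0)$ that transforms by $\theta$ under $N_{n+1}$ on the left and under $K_{n+1}$ on the right. If $m\leq n$, $h\in\GL_m(F_0)$ and $\mathcal W(\diag(h,1))\neq0$, then $h\in N_mK_m$.}
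For $y\in\varpi^rO^m$, let $n(y)$ be the unipotent matrix with $y$ in the first $m$ entries of column $m+1$. The relation $h\,n(y)=n(hy)\,h$ gives
\[
\psi_0(\varpi^{-2r}y_m)=\psi_0(\varpi^{-2r}(hy)_m).
\]
Therefore the last row of $h$ is congruent to $(0,\dots,0,1)$ modulo $\varpi^r$. It follows that $h\in N_m\GL_{m-1}(F_0)K_m$, and we conclude by induction on $m$. The same statement holds with $\theta^{-1}$ in place of $\theta$.

\smallskip\noindent(3) The Rankin--Selberg integrals
\[
\lambda_1(u)=\int_{N_n\backslash H}\mathcal W_u(h)\,dh,\qquad
\lambda_2(u)=\int_{N_n\backslash H}\mathcal W_u(g\,{}^th^{-1})\,dh
\]
converge absolutely for tempered $\pi$ \cite{JPSS}, and they are $H$-invariant. Let $u\in\pi^{K,\psi}$. The involution $x\mapsto g\,{}^tx^{-1}g$ preserves $K$ and $N$ and inverts their characters. So (2) applies to the integrands of both $\lambda_1(u)$ and $\lambda_2(gu)$, and gives
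\[
\lambda_1(u)=\lambda_2(gu)=\vol(N_n\backslash N_nK_n)\,\mathcal W_u(1).
\]
By (1) and multiplicity one, $\lambda_1$ and $\lambda_2$ are nonzero multiples of $\lambda$. This proves \ref{TD2}.

\smallskip\noindent(4) The matrix $w_n^{-1}w_{n+1}$ is a cyclic permutation of order $n+1$. Every matrix congruent to it modulo $\varpi$ has $e_{n+1}$ as a cyclic vector and $e_{n+1}^*$ as a cyclic covector. This proves \ref{TD1}.

\smallskip\noindent(5) Let $\xi$ be the nilpotent matrix with $\xi e_i=e_{i+1}$ for $i\leq n$. On $K_{n+1}$ we have
\[
\theta(1+\varpi^rB)=\psi_0(\varpi^{-r}\tr(\xi B)).
\]
Suppose that $\theta$ is trivial on the intersection of $K_{n+1}$ with the unipotent radical of the stabilizer of a subspace $W'\subset V_w$. Then $\xi$ preserves the reduction of $W'\cap O^{n+1}$ modulo $\varpi$. Every nonzero $\xi$-stable subspace contains $e_{n+1}$, and no proper one contains $e_1$.

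For a $w$-subspace $W$, take $W'=W\subset V_w^\flat$. This shows that $(K,\psi)$ is cuspidal at $w$. For a $\ov w$-subspace $W$, the group $g^{-1}N_Wg$ corresponds to $W'=w_{n+1}W^\perp$, which is proper and contains $e_1$. So the conjugate of $(K,\psi)$ is cuspidal at $\ov w$. This proves \ref{TD3}.
\end{proof}

\subsection{Uniform pairs}
For the rest of the section, $F$ is a field. Let $\fkh\subset\fku$ be the Lie algebras of $\U(V^\flat)\subset\U(V)$. The form
\[
\langle X,Y\rangle=\tr_{F/\BQ_p}\tr(XY)
\]
is nondegenerate on both. For a $\BZ_p$-lattice $\fkl$ in either of them, $\fkl^*$ denotes the dual lattice. For $X\in\fku$, let $X^\flat\in\fkh$ be the compression of $X$ to $V^\flat$. Then $\langle X,Y\rangle=\langle X^\flat,Y\rangle$ for $Y\in\fkh$. Let $\psi_0$ now be a character of $\BQ_p$ with kernel $\BZ_p$.

Fix an $O_F$-lattice $L=L^\flat\oplus O_Fe$ in $V$, and put
\[
\fku_r=\{X\in\fku\mid XL\subset p^rL\},\qquad\fkh_r=\fkh\cap\fku_r.
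\]
For $r\geq2$, the sets $U_r=\exp(\fku_r)$ and $H_r=\exp(\fkh_r)$ are the principal congruence subgroups of level $p^r$. Put $K_r=H_r\times U_r$. If $s\leq r\leq2s-2$, then $\exp$ induces group isomorphisms $\fku_s/\fku_r\simeq U_s/U_r$ and $\fkh_s/\fkh_r\simeq H_s/H_r$.

Let $\tau$ be an irreducible representation of $\U(V)$. A \emph{frequency set} of $\tau$ is a coset $\xi+\fkl^*$, where $\fkl\subset\fku_2$ is a lattice such that $\exp(\fkl)$ is a group, and $\exp X\mapsto\psi_0(\langle\xi,X\rangle)$ is a character of this group occurring in $\tau$. We use the same term for $\U(V^\flat)$. The next lemma is Howe's intertwining argument.

\begin{lemma}\label{lem:howe}
Any two frequency sets of $\tau$ contain conjugate elements.
\end{lemma}

\begin{proof}
Let the sets be $\xi+\fkl^*$ and $\xi'+\fkl'^*$. By irreducibility, the translate by some $x$ of an eigenvector for the second character has nonzero projection to the eigenspace of the first. The two characters then agree on $\exp(\fkl)\cap x\exp(\fkl')x^{-1}$. Hence
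\[
\xi-x\xi'x^{-1}\in(\fkl\cap x\fkl'x^{-1})^*=\fkl^*+x\fkl'^*x^{-1}.\qedhere
\]
\end{proof}

\begin{definition}\label{def:uniform}
Let $c\geq0$. An irreducible representation $\pi=\pi^\flat\boxtimes\pi^\sharp$ of $G$ is \emph{$c$-uniform of size $\rho$} if $\pi^\flat$ and $\pi^\sharp$ have frequency sets $\Omega^\flat$ and $\Omega^\sharp$ such that
\[
|\alpha|\leq p^\rho,\qquad|\beta|\leq p^\rho,\qquad|\alpha+\beta|\geq p^{\rho-c}
\]
for all eigenvalues $\alpha$ of elements of $\Omega^\flat$ and all eigenvalues $\beta$ of elements of $\Omega^\sharp$.
\end{definition}

For example, this holds with $c=0$ if all eigenvalues for one factor have absolute value $p^\rho$ and those for the other factor are smaller. Twists are of this kind.

\begin{lemma}\label{lem:twist}
Let $\pi^\flat\boxtimes\pi^\sharp$ be irreducible and let $\rho_0$ be a real number. For all but finitely many characters $\chi$ of $\U(1)$, the representation $(\pi^\flat\otimes\chi\circ\det)\boxtimes\pi^\sharp$ is $0$-uniform of size at least $\rho_0$.
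\end{lemma}

\begin{proof}
Choose $r$ such that $K_r$ has a nonzero fixed vector. For each $\chi$ there is $a\in F$ with $\ov a=-a$ such that $\chi(\det\exp Y)=\psi_0(\langle a,Y\rangle)$ for all $Y\in\fkh_2$. Then $a+\fkh_r^*$ and $\fku_r^*$ are frequency sets of the two factors. The eigenvalues of elements of $\fkh_r^*$ and $\fku_r^*$ are bounded. Hence the twist is $0$-uniform with $p^\rho=|a|$ as soon as $|a|$ is large. Since $\U(1)$ is compact, only finitely many $\chi$ have $|a|$ below a given bound.
\end{proof}

\subsection{The non-split case}\label{sec:nonsplit}

\begin{lemma}\label{lem:null}
Let $\xi\in\fku$.
\begin{enumerate}[label=(\roman*)]
\item If $\xi$ and $\xi^\flat$ are nilpotent, then $0$ lies in the closure of the $H$-conjugacy class of $\xi$.
\item If $\xi$ and $\xi^\flat$ have no common eigenvalue, then $\xi$ preserves no nonzero subspace of $V^\flat$, and $e$ is a cyclic vector for $\xi$.
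\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Cramer's rule,
\[
((t-\xi)^{-1}e,e)=\det(t-\xi^\flat)/\det(t-\xi)=t^{-1}.
\]
Thus $(\xi^ie,e)=0$ for $i\geq1$. The span $W$ of the vectors $\xi^ie$, $i\geq1$, is therefore totally isotropic, $\xi$-stable and contained in $V^\flat$. Choose a dual isotropic subspace $W'\subset V^\flat$, and write $V=W\oplus V_0\oplus W'$ with $V_0=(W\oplus W')^\perp$. Conjugate $\xi$ by the element of $H$ that acts by $(p^m,1,p^{-m})$ on the three summands. As $m\to\infty$, the result tends to the block diagonal part of $\xi$. This part is nilpotent and kills $e$, so it is a nilpotent element of $\fkh$. By the Jacobson--Morozov theorem, its conjugates under $H$ approach $0$.

(ii) On a $\xi$-stable subspace of $V^\flat$, the endomorphisms $\xi$ and $\xi^\flat$ coincide, so the subspace is zero. Apply this to the orthogonal complement of $F[\xi]e$.
\end{proof}

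\begin{theorem}\label{thm:nonsplit}
For each $c\geq0$ there is $\rho_0=\rho_0(v,c)$ such that every distinguished irreducible representation of $G$ that is $c$-uniform of size at least $\rho_0$ has a test datum.
\end{theorem}

\begin{proof}
Otherwise there is a sequence of counterexamples $\pi$ whose sizes $\rho$ tend to infinity. All objects below depend on the term of the sequence, and limits are taken along it. We pass to subsequences freely.

\smallskip\noindent(1) \emph{Choice of $(K,\psi)$.}
Let $r\geq2$ be the smallest integer such that $\lambda$ is nonzero on $\pi^{K_r}$. Then $p^{-r}\fkh_0^*$ and $p^{-r}\fku_0^*$ are frequency sets of the two factors. By Lemma \ref{lem:howe}, there are $\alpha,\beta$ as in Definition \ref{def:uniform} of absolute value $O(p^r)$. Hence $r-\rho$ is bounded below, and $r\to\infty$.

Put $b=\lfloor r/10\rfloor$ and $K=K_{r-2b}$. The group $K/K_r$ is abelian, so it has a character $\psi$ such that $\lambda$ is nonzero on $\pi^{K,\psi}$. Write
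\[
\psi(\exp Y,\exp X)=\psi_0\bigl(p^{-r}\langle\eta,Y\rangle+p^{-r}\langle\xi,X\rangle\bigr),\qquad\eta\in\fkh_0^*,\quad\xi\in\fku_0^*.
\]
Here $\eta$ and $\xi$ are determined modulo $p^{2b}$. By Lemma \ref{lem:howe}, we may choose them so that $p^{-r}\eta$ and $p^{-r}\xi$ are conjugate to elements of $\Omega^\flat$ and $\Omega^\sharp$. Since $\psi$ is trivial on $K\cap H$, we have $\eta+\xi^\flat\in p^{2b}\fkh_0^*$. By compactness we may assume that $\xi\to\xi_\infty$. Then $\eta\to-\xi_\infty^\flat$.

\smallskip\noindent(2) \emph{The elements $\xi_\infty$ and $\xi_\infty^\flat$ have no common eigenvalue.}
If $r-\rho$ is bounded, this follows from the inequality $|p^r\alpha+p^r\beta|\geq p^{\rho-r-c}$. Otherwise we may assume that $r-\rho\to\infty$, and then $\xi_\infty$ and $\xi_\infty^\flat$ are nilpotent. By Lemma \ref{lem:null}(i) there is a fixed $h\in H$ with $h\xi_\infty h^{-1}\in p\fku_0^*$. Far along the sequence we have
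\[
h\xi h^{-1}\in p\fku_0^*,\qquad h\eta h^{-1}\in p\fkh_0^*,\qquad h^{-1}K_{r-1}h\subset K.
\]
Thus $K_{r-1}$ fixes $h\pi^{K,\psi}$ pointwise. As $\lambda$ is $H$-invariant, it is nonzero on this space. This contradicts the minimality of $r$.

\smallskip\noindent(3) \emph{Cuspidality.}
The orthogonal complement of $\Lie N_W$ in $\fku$ is the Lie algebra of the stabilizer of $W$. By (2) and Lemma \ref{lem:null}(ii), the form $\langle\xi_\infty,\cdot\rangle$ is nonzero on $\Lie N_W$ for every $w$-subspace $W$. The set of $w$-subspaces is compact. Hence there is $m$ such that, for each $W$, some $X\in\fku_0\cap\Lie N_W$ satisfies $\langle\xi_\infty,X\rangle\notin p^m\BZ_p$. Far along the sequence, $\xi\equiv\xi_\infty$ modulo $p^m\fku_0^*$ and $2b\geq m$. Then $\psi(1,\exp(p^{r-2b}X))\neq1$. This proves \ref{TD3}.

\smallskip\noindent(4) \emph{Choice of $g$.}
Put $g=(1,\exp(p^{r-3b}\xi))$. For $(k_1,k_2)\in K$, put $\gamma=k_1^{-1}\exp(p^{r-3b}\xi)k_2$. Then
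\[
p^{-(r-3b)}(\gamma-1)\to\xi_\infty,
\]
uniformly in $(k_1,k_2)$. By Lemma \ref{lem:null}(ii), $e$ is cyclic for $\xi_\infty$. This is an open condition, so \ref{TD1} holds far along the sequence.

\smallskip\noindent(5) \emph{The element $g$ acts on $\pi^{K,\psi}$ by a scalar.}
For large $b$, the element $\exp(p^{r-3b}\xi)$ lies in $U_{r-4b}$. This group acts on $\pi^{K_r}$ through its abelian quotient $U_{r-4b}/U_r$, so it preserves $\pi^{K,\psi}$. Take two characters of $U_{r-4b}$ occurring in $\pi^{K,\psi}$, given as in (1) by $\xi',\xi''\in\xi+p^{2b}\fku_0^*$. By Lemma \ref{lem:howe}, we may choose $\xi'$ and $\xi''$ conjugate. Then
\[
0=\langle\xi',\xi'\rangle-\langle\xi'',\xi''\rangle
=2\langle\xi'-\xi'',\xi\rangle+\langle\xi'-\xi'',\xi'+\xi''-2\xi\rangle.
\]
The last term lies in $p^{4b}\langle\fku_0^*,\fku_0^*\rangle$. For large $b$ this gives $\langle\xi'-\xi'',\xi\rangle\in p^{3b}\BZ_p$, so the two characters agree at $\exp(p^{r-3b}\xi)$. Hence $g$ acts by a scalar, and \ref{TD2} holds.

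Thus $(K,\psi,g)$ is a test datum far along the sequence, a contradiction.
\end{proof}

\section{The Hodge--Tate period map}\label{sec:HT}

We return to the global situation. Fix places $\nu\mid v\mid p$ of $E$, $F_0$ and $\BQ$, with $p\neq\ell$. All spaces in this section are over the completion $\breve E$ of the maximal unramified extension of $E_\nu$. Let $O$ be the ring of integers of a large finite extension of $\BQ_\ell$, and put $\Lambda=O/\ell^N$. We use the \'etale cohomology of \cite{Hub,Sch}.

\subsection{Flag varieties}
Let $K=K_pK^p\subset\wt G(\BA_f)$ be neat. We assume that $K_p$ is pro-$p$ and is the product of a subgroup $K_v\subset G_v$ and a subgroup of the remaining factors. Put $K_H=K\cap\wt H(\BA_f)$, and let $Y$ be the Shimura variety of $\wt H$ of level $K_H$.

Let $\CX$ be the Shimura variety of $\wt G$ with tame level $K^p$ and infinite level at $p$. It has the Hodge--Tate period map $\pi_\HT\colon\CX\to\Fl$. This map satisfies $\pi_\HT(xg)=g^{-1}\pi_\HT(x)$ for $g\in G_v$, and is invariant under Hecke correspondences away from $v$. The flag varieties of $\wt H$ and $\wt G$ are
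\[
\Fl_H=\BP(V^\flat\otimes_{F,\sigma}\breve E)\hookrightarrow\Fl=\BP(V^\flat\otimes_{F,\sigma}\breve E)\times\BP(V\otimes_{F,\sigma}\breve E),
\]
with the diagonal embedding. Here $\sigma\colon F\to\breve E$ is the given embedding or its conjugate. Let $w$ be the place of $F$ that it induces.

The choice of $\sigma$ is fixed by the following description of the Beauville--Laszlo modification $\CE_x$ attached to a geometric point $x$ of $\BP(V\otimes_{F,\sigma}\breve E)$. On the Fargues--Fontaine curve of $F_w$, let $\CE_x^+\supset V_w\otimes\CO$ be the modification of colength one along the line $x$. If $v$ is split, then $\CE_x=\CE_x^+$. Otherwise $\CE_x\subset\CE_x^+$ is the modification of colength one along $x^\perp$ at the conjugate point of the curve, and it is a hermitian bundle of degree zero. The same applies to $V^\flat$. On the other factors of $\wt G_{\BQ_p}$, the Hodge cocharacter is central.

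\begin{lemma}\label{lem:disjoint}
If $g\in G_v$ is regular semi-simple, then $\Fl_H\cap g\Fl_H=\emptyset$.
\end{lemma}

\begin{proof}
A point of the intersection gives an eigenvector of $\gamma=g_1^{-1}g_2$ in a scalar extension of $V^\flat$. It is orthogonal to all the vectors $\gamma^ie$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:newton}
Let $x$ be a geometric point of $\Fl_H$. Then one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item The place $v$ is non-split, and $x$ is basic for both $\wt H$ and $\wt G$.
\item The point $x$ is not basic for $\wt G$. There is a $w$-subspace $W$ such that $N_W$ fixes $x$ and acts trivially on the graded pieces of the Harder--Narasimhan filtration of $\CE_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\CE_x=\CE_x^\flat\oplus\CO$, where $\CE_x^\flat$ is attached to $V^\flat$. Let $\CP\subset\CE_x^\flat$ be the part of positive slope. If $\CP=0$, then $\CE_x^\flat$ is semi-stable of degree zero, and (i) holds.

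Suppose that $\CP\neq0$. The subsheaf $\CP\cap(V_w^\flat\otimes\CO)$ has colength at most one in $\CP$, so its degree is nonnegative. A subsheaf of nonnegative degree of a trivial bundle has the form $W\otimes\CO$. It follows that $\CP$ has degree one, hence is semi-stable, and that $x\in\BP(W)$.

If $v$ is split, then $\CE_x/\CP=(V_w/W)\otimes\CO$, and the Harder--Narasimhan filtration is $\CP\subset\CE_x$. If $v$ is non-split, the hermitian form vanishes on $\CP$ for slope reasons. So $W$ is totally isotropic, and by self-duality the filtration is $\CP\subset\CP^\perp\subset\CE_x$. Generically on the curve, these filtrations are $W\subset V_w$ and $W\subset W^\perp\subset V_w$. In both cases $N_W$ acts trivially on the graded pieces. In particular it fixes $W$ pointwise, and so it fixes $x$.
\end{proof}

\subsection{Recollection of Igusa stacks}
We use the following known results. A superscript $\circ$ denotes the basic locus, which is open.

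\begin{theorem}\label{thm:igusa}
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item There is a v-stack $\Igs$ over $\Bun_{\wt G}$ and a Hecke-equivariant isomorphism
\[
\CX\simeq\Igs\times_{\Bun_{\wt G}}\Fl
\]
over $\Fl$. The group $\wt G(\BQ_p)$ acts through the second factor.
\item Let $v$ be non-split. There is a totally definite hermitian space $V'^\flat$, isomorphic to $V^\flat$ at the finite places prime to $p$, with the following property. Let $I_H\subset I$ be the groups attached to $V'^\flat\subset V'^\flat\oplus Fe$ in the same way as $\wt H\subset\wt G$, and put
\[
\CS=I(\BQ)\backslash I(\BA_f)/K^p,\qquad\CS_H=I_H(\BQ)\backslash I_H(\BA_f)/K_H^p.
\]
Let $M_\infty\to\Fl^\circ$ be the $I(\BQ_p)$-torsor given by the basic local Shimura variety of infinite level. Then
\[
\pi_\HT^{-1}(\Fl^\circ)\simeq(M_\infty\times\CS)/I(\BQ_p),
\]
Hecke-equivariantly. The same holds for $\wt H$, compatibly with the map $\CS_H\to\CS$.
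\end{enumerate}
\end{theorem}

Part (i) holds for all Shimura data of Hodge type and all primes, see \cite{MZh,DvHKZ} and \cite[\S1]{Kim}. Part (ii) is the uniformization of the basic locus \cite[Thm.~6.30]{RZ}, written at infinite level. See \cite{PR,SW} for general groups and primes, and \cite{Kim} for functoriality. In the moduli description of \cite{RSZ} by triples $(A_0,A^\flat,A)$, the space $V'^\flat$ is $\Hom_F(A_0,A^\flat)\otimes\BQ$ at a basic point, and the map from $\wt H$ is given by $A=A^\flat\times A_0$.

Put $\CF=R\pi_{\HT*}\Lambda$, viewed on the stack $[\Fl/K_p]$. Define $\CF_H$ on $[\Fl_H/K_{H,p}]$ in the same way. For non-split $v$, put
\[
\CA=C^\infty(\CS,O),\qquad\CA_H=C^\infty(\CS_H,O).
\]
A smooth representation $\CB$ of $I(\BQ_p)$ over $O$ gives, through $M_\infty$, a sheaf $\ul\CB$ on $[\Fl^\circ/K_p]$ with stalks $\CB\otimes\Lambda$. We use the same notation for $I_H(\BQ_p)$. By Theorem \ref{thm:igusa}(ii), the restrictions of $\CF$ and $\CF_H$ to the basic loci are $\ul\CA$ and $\ul{\CA_H}$. The natural map between them is induced by restriction of functions.

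\subsection{The non-basic locus}
Let $\psi$ be a character of $K_v$, extended trivially to $K_p$, and put $\CF_\psi=\CF\otimes\psi^{-1}$. Since $K_v$ is compact, the subset
\[
D=K_v\cdot\Fl_H\subset\Fl
\]
is closed. It is also stable under generalization, so it defines a spatial diamond. Let $j\colon D^\circ\to D$ be the inclusion of its basic locus. By Lemma \ref{lem:newton}, $D^\circ$ is empty when $v$ is split.

\begin{proposition}\label{prop:nonbasic}
If $(K_v,\psi)$ is cuspidal at $w$, then the map
\[
R\Gamma([D/K_p],j_!j^*\CF_\psi)\longrightarrow R\Gamma([D/K_p],\CF_\psi)
\]
is an isomorphism.
\end{proposition}

\begin{proof}
Put $D'=D\setminus D^\circ$. We must show that $R\Gamma([D'/K_p],\CF_\psi)=0$. It suffices to show that the derived pushforward of $\CF_\psi$ to the topological space $|D'|/K_p$ has zero stalks.

Every orbit in $D'$ contains a point of $\Fl_H$. Let $x$ be a geometric point over it. The stalk at this orbit is $R\Gamma(\Gamma_x,\CF_{\psi,x})$, where $\Gamma_x$ is a profinite group, an extension of the stabilizer of the underlying point by its decomposition group. The stabilizer of the geometric point $x$ in $K_p$ is a normal pro-$p$ subgroup of $\Gamma_x$. By the Hochschild--Serre spectral sequence, it is enough to show that this subgroup has no invariants in $H^*(\CF_{\psi,x})$.

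Let $W$ be as in Lemma \ref{lem:newton}(ii). The stabilizer of $x$ contains $K_v\cap N_W$. The map $\pi_\HT$ is quasi-compact and quasi-separated. So Theorem \ref{thm:igusa}(i) and base change \cite[Prop.~17.6]{Sch} show that $\CF$ is pulled back from $\Bun_{\wt G}$. The automorphisms of a bundle that are trivial on its Harder--Narasimhan graded pieces act trivially on the stalks of any \'etale complex on $\Bun_{\wt G}$, by \cite[Prop.~III.5.1, Prop.~V.2.2]{FS}. Hence $N_W$ acts trivially on $H^*(\CF_x)$.

It follows that $K_v\cap N_W$ acts on $H^*(\CF_{\psi,x})$ by the nontrivial character $\psi^{-1}$. Its values are $p$-power roots of unity, and $p$ is invertible in $\Lambda$. So there are no invariants.
\end{proof}

\subsection{The basic locus}
Let $v$ be non-split, and put $J_H=I_H(\BQ_p)$. Fix a $\BZ[1/p]$-valued Haar measure on $J_H$ that gives volume one to some open pro-$p$ subgroup. We have a finite decomposition $\CS_H=\bigsqcup_i\Gamma_i\backslash J_H$, where the $\Gamma_i$ are discrete, cocompact and torsion-free. The quotient measures define an integral $\CA_H\to O$. It is a multiple of the integral for the invariant measure on $I_H(\BQ)\backslash I_H(\BA_f)$. Let $\CA_H^0$ be its kernel.

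\begin{proposition}\label{prop:basic}
The trace map
\[
\tr_Y\colon H^{2n-1}(Y,\Lambda(n))\longrightarrow H^1(\breve E,\Lambda(1))
\]
vanishes on the image of $H^{2n-1}([\Fl_H/K_{H,p}],j_!\ul{\CA_H^0}(n))$.
\end{proposition}

\begin{proof}
Put $d=n-1=\dim Y$, and let $C$ be a completed algebraic closure of $\breve E$. For a smooth representation $\CB$ of $J_H$, the complex
\[
R\Gamma([\Fl_H/K_{H,p}]_C,j_!\ul\CB(d))
\]
lies in degrees at most $2d$. Denote its cohomology in degree $2d$ by $\Theta(\CB)$. The functor $\Theta$ is right exact and commutes with direct sums. The map $\tr_Y$ comes from the Galois-equivariant trace $R\Gamma(Y_C,\Lambda(d))\to\Lambda[-2d]$. A map to $\Lambda[-2d]$ from a complex in degrees at most $2d$ is determined by its effect in degree $2d$. So it suffices to show that the geometric trace vanishes on the image of $\Theta(\CA_H^0)$.

Let $M$ be the basic local Shimura variety of $\wt H$ of level $K_{H,p}$. It is a smooth rigid space of dimension $d$, and a $J_H$-torsor over $[\Fl_H^\circ/K_{H,p}]$. Hence
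\[
\Theta(C_c^\infty(J_H))=H_c^{2d}(M_C,\Lambda(d)).
\]
The second, commuting action of $J_H$ on $C_c^\infty(J_H)$ corresponds to the action of $J_H$ on $M$, which preserves the trace. The module of coinvariants for this action is the trivial representation, via the Haar integral. Therefore the trace of $M$ equals $t\circ\Theta(\int)$ for a linear form $t$ on $\Theta(O)$.

The basic locus of $Y$ is $\bigsqcup_i\Gamma_i\backslash M$. Pushforward along the \'etale map from $\bigsqcup_iM$ is compatible with traces. It is obtained by applying $\Theta$ to the summation map $\bigoplus_iC_c^\infty(J_H)\to\CA_H$, which is surjective and compatible with integrals. So the trace on $\Theta(\CA_H)$ is again $t\circ\Theta(\int)$. It vanishes on the image of $\Theta(\CA_H^0)$.
\end{proof}

\section{Local heights}\label{sec:heights}

\subsection{Recollection of local heights}\label{sec:index}
We follow \cite[\S2]{Bei}, see also \cite[App.~B]{LL}. Let $X$ be smooth and projective of dimension $2n-1$ over $E_\nu$. Let $Z_1,Z_2$ be cycles of codimension $n$ with disjoint supports and with trivial classes in $H^{2n}(X,\Ql(n))$. Choose
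\[
\gamma\in H^{2n-1}(X\setminus|Z_2|,\Ql(n))
\]
whose boundary is the class of $Z_2$ with supports. Restrict $\gamma$ to the components of $Z_1$, take traces, and add them with the multiplicities of $Z_1$. Up to a sign convention, the result is
\[
\langle Z_1,Z_2\rangle_\nu=\tr_{Z_1}(\gamma)\in H^1(E_\nu,\Ql(1))\simeq\Ql.
\]
The pairing is independent of $\gamma$ and is symmetric up to sign. Pullback along a finite \'etale cover multiplies it by the degree, so its vanishing for our cycles does not depend on the level. The map $H^1(E_\nu,\Ql(1))\to H^1(\breve E,\Ql(1))$ is an isomorphism, so we may compute $\tr_{Z_1}(\gamma)$ over $\breve E$.

\subsection{Cohomology near the diagonal}
We keep the notation of Section \ref{sec:HT}. Assume that $\psi$ is trivial on $K_H$, and let $K'\subset K$ be its kernel. Then $Y$ maps to $X_{K'}$. Let $\Sigma$ contain the places above $p$ and all places where $K$ is not hyperspecial.

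Let $U\subset\Fl$ be a quasi-compact $K_v$-stable open subset containing $\Fl_H$. Then $\pi_\HT^{-1}(U)$ descends to a quasi-compact open subset $X_{K'}(U)$ of the adic space of $X_{K'}$. It contains the image of $Y$ and is stable under Hecke correspondences away from $p$. Its cohomology with coefficients in $\Lambda$ is finite, by \cite[Prop.~6.1.1]{Hub} and the finiteness of the cohomology of inertia. Hence
\[
Q=\varprojlim_NH^{2n-1}(X_{K'}(U),\Lambda(n))^{K,\psi}=\varprojlim_NH^{2n-1}([U/K_p],\CF_\psi(n))
\]
is a finitely generated $O$-module with a Hecke action. Pullback to $Y$, followed by $\tr_Y$, defines
\[
\tau\colon Q\longrightarrow H^1(\breve E,O(1))=O.
\]

\begin{theorem}\label{thm:key}
Assume that $(K_v,\psi)$ is cuspidal at $w$.
\begin{enumerate}[label=(\roman*)]
\item If $v$ is split, then $\tau=0$.
\item Let $v$ be non-split. Let $\fkm$ be a character of $\BT^\Sigma$ such that every $\fkm$-eigenvector in $\CA\otimes\Ql$ has integral zero over $\CS_H$. Then $\tau$ vanishes on the generalized $\fkm$-eigenspace of $Q\otimes\Ql$.
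\end{enumerate}
\end{theorem}

\begin{proof}
Modulo $\ell^N$, the map $\tau$ factors through $H^{2n-1}([D/K_p],\CF_\psi(n))$. If $v$ is split, this group is zero by Proposition \ref{prop:nonbasic}. This proves (i).

Let $v$ be non-split. We may assume that $\fkm$ occurs in $Q\otimes\Ql$ and, after enlarging $O$, that it is defined over $O$. Since $p$ is invertible in $O$, the representation $\CA$ of $I(\BQ_p)$ has a canonical decomposition by depth,
\[
\CA=\bigoplus_r\CA_r,
\]
and each $\CA_r$ is generated by its vectors fixed by one compact open subgroup \cite[App.~A]{Dat}. The Hecke operators preserve each summand. Cohomology of sheaves on $[D/K_p]$ commutes with direct sums. So Proposition \ref{prop:nonbasic} gives a Hecke-equivariant decomposition
\[
H^{2n-1}([D/K_p],\CF_\psi(n))=\bigoplus_rH^{2n-1}([D/K_p],j_!\ul{\CA_r}\otimes\psi^{-1}(n)),
\]
compatible with the change of $N$. Projecting to the $r$-th summand before pulling back to $Y$, we obtain linear forms $\tau_r\colon Q\to O$. Modulo $\ell^N$, each class has only finitely many nonzero components. Therefore
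\begin{equation}\label{eq:sum}
\tau=\sum_r\tau_r,
\end{equation}
and the series converges $\ell$-adically.

Fix $r$. Since $\CS$ is compact, the space $\CA_r\otimes\Ql$ is a direct sum of finitely many Hecke eigenspaces. Choose a Hecke operator $T$ with coefficients in $O$ such that $\fkm(T)\neq0$ and $T$ kills the eigenspaces other than that of $\fkm$. By assumption, restriction of functions maps $T\CA_r$ into $\CA_H^0$. Proposition \ref{prop:basic} then gives $\tau_r\circ T=0$ modulo every $\ell^N$, so $\tau_r\circ T=0$.

The operator $T$ is invertible on the generalized $\fkm$-eigenspace of $Q\otimes\Ql$. Hence $\tau_r$ vanishes on that space. This holds for every $r$, and (ii) follows from \eqref{eq:sum}.
\end{proof}

\subsection{Proof of the main theorem}\label{sec:proof}
We need one automorphic result, a direction of the global Gan--Gross--Prasad conjecture \cite[Thm.~1.8]{BLZZ}. Let $V'^\flat$ be a hermitian space of dimension $n$. Let $\pi'$ be a cuspidal automorphic representation of $\U(V'^\flat)\times\U(V'^\flat\oplus Fe)$ whose weak base change $\Pi_n\boxtimes\Pi_{n+1}$ is cuspidal and hermitian. If the period over $\U(V'^\flat)$ is nonzero on $\pi'$, then $L(\frac12,\Pi_n\times\Pi_{n+1})\neq0$.

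\begin{proof}[Proof of Theorem \ref{thm:main}]
For each $v\in S$, Theorem \ref{thm:split} or Theorem \ref{thm:nonsplit} provides a test datum $(K_v,\psi,g)$. Define $\phi_{1,v}$ and $\phi_{2,v}$ by \eqref{eq:phi}. Part (i) is \eqref{eq:J}.

For (ii), let $\Sigma$ contain the archimedean places, all places with the same residue characteristic as a place of $S$, and all places at which one of the data is ramified. It suffices to treat a single place $\nu\mid v$, since we may multiply the operators $T_0$ obtained for the different places.

\smallskip\noindent(1) \emph{Separation.}
All $\BT^\Sigma$-translates of $Z(\phi_1)$ lie over $K_v\Fl_H$, and those of $Z(\phi_2)$ lie over $K_vg^{-1}\Fl_H$. These two closed subsets of $\Fl$ are disjoint, by \ref{TD1} and Lemma \ref{lem:disjoint}. In particular the cycles have disjoint supports.

\smallskip\noindent(2) \emph{Reductions.}
By \ref{TD3}, we may assume that $(K_v,\psi)$ is cuspidal at $w$. Indeed, in the other case we translate both cycles by $g^{-1}$ and exchange them. This replaces $(K_v,\psi)$ by the inverse of its conjugate and preserves the separation in (1).

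Away from $v$, the function $\phi_1$ is a finite linear combination of characteristic functions of double cosets. By linearity we may assume that there is only one. After a translation away from $v$, it is the coset of the identity. We choose $K$ as in Section \ref{sec:HT}. Then, on $X_{K'}$,
\[
Z(\phi_1)=\sum_{k\in K/K'}\psi(k)^{-1}[Y_k].
\]

\smallskip\noindent(3) \emph{Choice of $T_0$.}
Since $\Fl_H$ is quasi-compact, it has a quasi-compact open neighborhood disjoint from the closed set over which the second cycle lies. This neighborhood has finitely many $K_v$-translates. Let $U$ be their union, and form $Q$ and $\tau$ as above.

If $v$ is non-split, the Hecke characters of $\pi$ and $\pi^\vee$ satisfy the hypothesis of Theorem \ref{thm:key}(ii). Indeed, an eigenvector in $\CA\otimes\Ql$ is a sum of products of a character of the torus $Z^\BQ$ and an automorphic form on the definite unitary group. The representations generated by these forms have weak base change $\Pi_n\boxtimes\Pi_{n+1}$ or its dual. The central value vanishes in both cases, so the periods vanish by the result recalled above.

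The space $Q\otim\Ql$ is finite-dimensional. Hence there is $T_0\in\BT^\Sigma$, with eigenvalue $1$ on $\pi$ and $\pi^\vee$, whose transpose maps $Q\otimes\Ql$ into the sum of the generalized eigenspaces of these two characters. Here we use that transposition exchanges the two characters. By Theorem \ref{thm:key}, we have $\tau\circ{}^tT_1=0$ for all $T_1\in T_0\BT^\Sigma$.

\smallskip\noindent(4) \emph{Conclusion.}
Let $\gamma$ be a class as in \S\ref{sec:index} for the cycle $T_2Z(\phi_2)$. The support of this cycle does not meet $X_{K'}(U)$, so $\gamma$ restricts to $X_{K'}(U)$. Let $\gamma_\psi\in Q\otimes\Ql$ be the $\psi$-component of the restriction. By the projection formula,
\[
\langle T_1Z(\phi_1),T_2Z(\phi_2)\rangle_\nu
=\tr_{Z(\phi_1)}\bigl({}^tT_1(\gamma|_{X_{K'}(U)})\bigr)
=[K:K']\,\tau({}^tT_1\gamma_\psi)=0.\qedhere
\]
\end{proof}

Corollary \ref{cor:twist} follows from Theorem \ref{thm:main} and Lemma \ref{lem:twist}.

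\begin{remark}
At a split place the proof uses neither the Hecke operator $T_0$ nor the vanishing of the central value. The first cycle is responsible for the vanishing above one of the two places of $F$, and the second cycle for the vanishing above the other.
\end{remark}

\section{Application to the relative trace formula}\label{sec:rtf}

\subsection{The analytic local terms}
We recall the analytic side from \cite[\S7]{RSZ}. Put $G'=\Res_{F/F_0}(\GL_n\times\GL_{n+1})$. A regular semi-simple element $\gamma$ of $G'$ determines a hermitian space $V_\gamma^\flat$ of dimension $n$, compatibly with localization. Over a local field, the isomorphism class of $V_\gamma^\flat$ is a locally constant function of the image of $\gamma$ in the Jacquet--Rallis categorical quotient.

Let $f'=\bigotimes_uf'_u$ be a test function on $G'$ with regular semi-simple support at some place. Suppose that it is Gaussian at infinity, and that at each finite place $u$ it is a transfer of a function on $G_u$ and of zero on the group of the other hermitian space. Then $\Orb(\gamma,f'_u,0)$ vanishes unless $V^\flat_{\gamma,u}\simeq V^\flat_u$ for finite $u$, or unless $V^\flat_{\gamma,u}$ is positive definite for infinite $u$. The derivative of the trace formula is the sum over the places $v$ of the terms
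\[
\partial J_v(f')=\sum_\gamma\frac{d}{ds}\Big|_{s=0}\Orb(\gamma,f'_v,s)\cdot\prod_{u\neq v}\Orb(\gamma,f'_u,0),
\]
where $\gamma$ runs through the global regular semi-simple orbits.

\subsection{Comparison at the bad places}
Let $(K_v,\psi,g)$ be a test datum. Up to a volume factor, the pair $(\phi_{1,v},\phi_{2,v})$ corresponds to the function $f_v\in C_c^\infty(G_v)$ supported on $gK_v$ with $f_v(gk)=\psi(k)$.

\begin{proposition}\label{prop:rtf}
The function $f_v$ has a transfer $f'_v$ with regular semi-simple support such that $\partial J_v(f')=0$ for every $f'$ as above with this component at $v$.
\end{proposition}

\begin{proof}
A transfer exists by \cite{Zha14}. By \ref{TD1}, the image of the support of $f_v$ in the categorical quotient is contained in a compact open set of regular semi-simple points whose hermitian space is $V_v^\flat$. Multiply the transfer by the characteristic function of the preimage of this set. The product $f'_v$ is again a transfer of $f_v$.

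Suppose that $\gamma$ contributes to $\partial J_v(f')$. Then $V_\gamma^\flat$ is isomorphic to $V^\flat$ at all finite places, including $v$, and it is totally positive definite. But $V^\flat$ has signature $(n-1,1)$ at exactly one real place. This contradicts the product formula for the invariants of hermitian spaces.
\end{proof}

Together with Theorem \ref{thm:main}, this matches the geometric and analytic local terms at every place of $S$: both are zero.

\end{document}
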